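\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mE}{\mathcal E}
\newcommand{\mP}{\mathcal P}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\mO}{\mathcal O}
\newcommand{\mA}{\mathcal A}
\newcommand{\mC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bm}{\mathbf m}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Two traveling waves at every subsonic speed]{Two finite energy traveling waves for the planar Gross--Pitaevskii equation at every subsonic speed}
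\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite energy traveling waves of the Gross--Pitaevskii equation in the plane. Bellazzini and Ruiz found one such wave for almost every subsonic speed, and Gui, Lai, Qin and Wei have recently reached every subsonic speed. We prove that at every subsonic speed there are at least two, not related by translations, phase changes or reflections.

The proof uses Morse theory with critical points at infinity. If the wave were unique, four distant copies of it placed on a rhombus would carry a homology class that has to disappear below six times its action, while no configuration of five copies can cancel it.
\end{abstract}

\maketitle

\section{Introduction}

The Gross--Pitaevskii equation
\[
i\partial_t\Psi=\Delta\Psi+(1-|\Psi|^2)\Psi
\]
is a basic model for superfluids, Bose--Einstein condensates and dark solitons in optics. We consider it in the plane. For functions that tend to $1$ at infinity, it formally conserves the following quantities:
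\begin{itemize}
\item \emph{Energy:}
\[
\mE(\Psi)=\int_{\R^2}\frac12|\nabla\Psi|^2+\frac14(1-|\Psi|^2)^2 ,
\]
\item \emph{Momentum} (first component):
\[
\mP(\Psi)=\frac12\int_{\R^2}\lan i\partial_1\Psi,\Psi-1\ran,\qquad \lan a,b\ran=\re(a\bar b).
\]
\end{itemize}
A traveling wave of speed $c>0$ is a solution $\Psi(x,t)=\psi(x_1-ct,x_2)$. Its profile solves
\begin{equation}\label{eq:TW}
ic\,\partial_1\psi+\Delta\psi+(1-|\psi|^2)\psi=0\quad\text{in }\R^2,
\end{equation}
which is the Euler--Lagrange equation of the action $I^c=\mE-c\mP$. By a \emph{wave} we always mean a nonconstant solution of \eqref{eq:TW} with finite energy.

Jones, Putterman and Roberts \cite{JR,JPR} predicted that waves exist exactly for $c\in(0,\sqrt2)$. Nonexistence for $c\ge\sqrt2$ is due to Gravejat \cite{G1,G2}. Waves of small speed were found in \cite{BS}, see also \cite{CP}, and waves with speed close to $\sqrt2$ in \cite{LWWY}. Minimization at fixed momentum \cite{BGS,CM} gives waves whose speed is not prescribed. In dimension three and higher, Mari\c s \cite{Ma} covered all subsonic speeds. In the plane, Bellazzini and Ruiz \cite{BR} obtained a wave for almost every $c\in(0,\sqrt2)$, with bounded action and Morse index at most one. Gui, Lai, Qin and Wei \cite{GLQW} then proved that $\mE\le C(I^c+\mathrm{ind})$ for all waves, and deduced existence for every $c\in(0,\sqrt2)$.

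One does not expect this to be the only wave. The computations of Chiron and Scheid \cite{CS} show further branches across the subsonic range, which start from higher order lumps of the KP-I equation (for these lumps see \cite{LWY}). Liu and Wei \cite{LW} constructed multi-vortex waves for small $c$. Such constructions are perturbative, and to our knowledge a second wave was not known to exist at a general subsonic speed.

Besides translations and constant phases, \eqref{eq:TW} is invariant under the group $G\cong\Z_2\times\Z_2$ generated by
\[
\sigma_1\psi(x)=\overline{\psi(-x_1,x_2)},\qquad \sigma_2\psi(x)=\psi(x_1,-x_2).
\]
Two waves are \emph{geometrically distinct} if no composition of these transformations takes one to the other. A function fixed by $\sigma_2$ will be called \emph{even}. Let $\gamma(c)$ be the mountain pass level of $I^c$ among even functions, that is, the infimum of $\max I^c$ over the paths of even functions in $1+H^1(\R^2)$ that go from $1$ to $\{I^c<0\}$. We prove the following theorem.

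\begin{thm}\label{thm:main}
For every $c\in(0,\sqrt2)$, equation \eqref{eq:TW} has two geometrically distinct nonconstant finite energy solutions $\psi_1$, $\psi_2$. They satisfy
\[
0<I^c(\psi_1)\le\gamma(c),\qquad 0<I^c(\psi_2)<6\gamma(c),
\]
and $\gamma$ is bounded on $[c_0,\sqrt2)$ for every $c_0>0$.
\end{thm}

The proof needs an energy bound that holds for waves of any Morse index. In contrast with the estimate of \cite{GLQW}, it is not quantitative.

\begin{thm}\label{thm:bound}
Given a compact set $J\subset(0,\sqrt2)$ and $L>0$, there is $C>0$ such that every wave with speed $c\in J$ and $I^c(\psi)\le L$ satisfies $\mE(\psi)\le C$ and $I^c(\psi)\ge1/C$.
\end{thm}

To prove Theorem \ref{thm:main} we assume that below the level $6\gamma(c)$ there is essentially one wave $Q$, of action $S$, and we look for a contradiction. The main ingredients are these:
\begin{itemize}
\item Palais--Smale sequences are not known to be bounded. By Theorem \ref{thm:bound}, one can decrease the action and increase the momentum at the same time when the momentum is large. We then treat the region of large momentum as if the action were negative there. This takes the place of the monotonicity argument of \cite{St}, used in \cite{BR}, and it works at every speed.

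\item The remaining Palais--Smale sequences are sums of $k$ distant copies of $Q$. They are critical points at infinity in the sense of Bahri \cite{Ba,BC}. Copies placed at points $\xi_j$ interact through a positive multiple of
\[
\sum_{i<j}\re\,(\tilde\xi_i-\tilde\xi_j)^{-2},\qquad \tilde\xi=\xi_1+i\sqrt{1-c^2/2}\;\xi_2 .
\]
This Calogero--Moser potential is familiar from the interaction of KP-I lumps \cite{GPS}. It determines the change of topology at the level $kS$. We do not assume that $Q$ is nondegenerate.

\item Among $G$-invariant functions, the potential changes sign three times along the family of rhombi. This creates a homology class of degree $3$ at the level $4S$. Two more copies of $Q$, suitably placed, kill the class strictly below $6S$. Hence it must be killed at the level $5S$. But that level carries no homology of degree $4$, since a rhombus with a copy of $Q$ at its center has only one change of sign.
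\end{itemize}

The results of \cite{CS} suggest that there are infinitely many waves at each subsonic speed. We do not prove this. Our argument also gives no Morse index bound for $\psi_2$, and it does not exclude that $I^c(\psi_1)=I^c(\psi_2)$.

Section 2 collects known facts and some identities, and Section 3 contains the proof of Theorem \ref{thm:bound}. In Section 4 we set up the variational problem and find the first wave. Sections 5 and 6 describe the critical points at infinity under the uniqueness assumption. The contradiction is reached in Section 7.

\section{Preliminaries}

\noindent{\bf Notation:} We write $\eta=1-|\psi|^2$, $j_a=\lan i\psi,\partial_a\psi\ran$ and $\beta=\sqrt{1-c^2/2}$. The norm of $L^p$ is $\|\cdot\|_p$ and the Fourier variable is $\omega$. The letters $C$ and $\nu$ stand for large and small positive constants. We pass to subsequences without further mention. Homology is singular, with coefficients in $\Z_2$.

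\medskip
The following facts come from \cite{Fa,BGS,G1,G2,G3}; see also \cite[Sections 2 and 6]{BR}.

\begin{lem}\label{lem:known}
Let $\psi$ be a wave of speed $c>0$. Then $c<\sqrt2$, and:
\begin{enumerate}
\item $\psi$ is real analytic, and $\|D^m\psi\|_\infty\le C_m$ for all $m\ge0$, uniformly in $\psi$ and $c$;
\item $\|1-|\psi|\|_\infty\ge\e(c)>0$, locally uniformly in $c\in(0,\sqrt2)$;
\item after a change of phase, which we always make, $\psi-1=O(|x|^{-1})$ and $|\eta|+|\nabla\psi|=O(|x|^{-2})$ at infinity;
\item $I^c(\psi)=\int|\partial_2\psi|^2>0$ and $c\mP(\psi)=\frac12\int\eta^2$.
\end{enumerate}
\end{lem}

By (1) and (2), the energy of a wave is bounded below, locally uniformly in $c$. Differentiating \eqref{eq:TW} we see that $\nabla\psi\in H^m$ for all $m$, and that $\|\partial_2\psi\|_{H^2}\le C\|\partial_2\psi\|_2$.

For $u\in1+H^1(\R)$, let
\[
B(u)=\int_\R\frac12|u'|^2+\frac14(1-|u|^2)^2-\frac c2\lan iu',u-1\ran
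\]
be the one-dimensional action. Following \cite[Section 6]{BR}, we use the quantities
\[
g=j_1-\frac c2\eta,\qquad h=\frac12|\partial_1\psi|^2-\frac12|\partial_2\psi|^2-\frac14\eta^2,
\]
which are constant for solutions that depend only on $x_1$. We also set
\[
\tilde h=h+\frac c2g,\qquad q=\lan\partial_1\psi,\partial_2\psi\ran+\frac c2j_2,\qquad
F=\Big(1+\frac{c^2}4\Big)\eta^2+c^2|\partial_2\psi|^2+\frac{c^2}4\Delta\eta .
\]

\begin{lem}
Every wave satisfies
\begin{gather}
\partial_1g+\partial_2j_2=0,\qquad \partial_1h+\partial_2\lan\partial_1\psi,\partial_2\psi\ran=0,\label{eq:cons}\\
-\Delta\eta+2\beta^2\eta-3\eta^2=4\tilde h+4|\partial_2\psi|^2,\label{eq:eta}\\
\hat q=\frac{\omega_1\omega_2}{2(\beta^2\omega_1^2+\omega_2^2)}\,\hat F,\qquad \widehat{\tilde h}=-\frac{\omega_2}{\omega_1}\,\hat q,\label{eq:four}\\
B(\psi(\cdot,x_2))=\frac12\int_\R|\partial_2\psi(x_1,x_2)|^2\,dx_1\quad\text{for all }x_2.\label{eq:ham}
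\end{gather}
\end{lem}

\begin{proof}
Multiplying \eqref{eq:TW} by $i\psi$, $\partial_1\psi$ and $\psi$ we get \eqref{eq:cons} and \eqref{eq:eta}. Multiplying by $\partial_2\psi$, and using $\partial_1j_2-\partial_2j_1=2\lan i\partial_1\psi,\partial_2\psi\ran$, we get $\partial_2l=\partial_1q$, where
\[
l=\frac12|\partial_1\psi|^2-\frac12|\partial_2\psi|^2+\frac14\eta^2+\frac c2j_1=\tilde h+\frac12\eta^2+\frac{c^2}4\eta .
\]
By \eqref{eq:eta}, $2\beta^2l=2\tilde h+F$. Since $\partial_1\tilde h=-\partial_2q$, this gives \eqref{eq:four}. Finally, $\int l\,dx_1$ is independent of $x_2$ and tends to $0$ at infinity. This is \eqref{eq:ham}, a Hamiltonian identity in the sense of \cite{Gui}.
\end{proof}

\section{Proof of Theorem \ref{thm:bound}}

By Lemma \ref{lem:known}(4), the energy bound follows from a bound on $\int\eta^2$. Assume that $\psi_n$ are waves with speeds $c_n\to c\in J$ and action at most $L$, and that $\Lambda_n=\int\eta_n^2\to\infty$. We drop the index $n$. Note that $\|\partial_2\psi\|_{H^2}+\|q\|_2\le C$.

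\medskip\noindent{\bf Step 1:} We claim that:
\begin{enumerate}
\item[a)] for every $\e>0$, the set $\{|g|+|h|+|\partial_2\psi|>\e\}$ is covered by $C_\e$ unit discs;
\item[b)] $\big|\int\eta^2\,\partial_1\partial_2\phi\big|\le C\|\Delta\phi\|_2$ for all $\phi\in C_0^\infty(\R^2)$;
\item[c)] $\|\tilde h\|_2^2=o(\Lambda)$.
\end{enumerate}

Let $u$ be $g$ or $h$. Then $\|\partial_2u\|_2\le C$, so \eqref{eq:cons} gives $\int(\omega_2^2+\omega_1^2/\omega_2^2)|\hat u|^2\le C$. Moreover $\int_\R(\omega_2^2+\omega_1^2/\omega_2^2)^{-1}d\omega_1=\pi$. Hence the part of $u$ with frequencies $|\omega_2|\le r$ is bounded by $C\sqrt r$ in $L^\infty$, and the rest is bounded by $C/r$ in $L^2$. Thus the set in a) has bounded measure for every $\e$. Since $g$, $h$ and $\partial_2\psi$ are uniformly Lipschitz, a) follows.

Estimate b) follows from \eqref{eq:four}, because $q$, $|\partial_2\psi|^2$ and $\partial_1\partial_2\eta$ are bounded in $L^2$.

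For c), fix $\delta\in(0,1)$. By \eqref{eq:four}, the region $|\omega_1|\ge\delta|\omega_2|$ contributes at most $C\delta^{-2}$ to $\|\tilde h\|_2^2$. In the complementary region $|\widehat{\tilde h}|\le|\hat F|$, and the last two terms of $\hat F$ are bounded in $L^2$ there. For the first term we use $|\widehat{\eta^2}|\le C\Lambda$ when $|\omega_2|\le r$, and $\|\partial_2\eta^2\|_2\le C$ when $|\omega_2|>r$. This gives the bound $C(\Lambda^2\delta r^2+r^{-2})$. Optimizing in $r$ we get $\|\tilde h\|_2^2\le C\delta^{-2}+C\sqrt\delta\,\Lambda$, which proves c).

\medskip\noindent{\bf Step 2:} The set $A=\{\eta\ge\beta^2/3\}$.

A bounded solution of \eqref{eq:TW} with $\partial_2\psi=g=h=0$ satisfies $\eta''=2\beta^2\eta-3\eta^2$ and $(\eta')^2=2\eta^2(\beta^2-\eta)$. So either $\eta=0$, or $\eta$ is a translate of $\beta^2\cosh^{-2}(\beta x_1/\sqrt2)$. By a) and compactness, there is a union $D$ of boundedly many discs of bounded radius with the following property. On a large fixed disc around any point outside $D$, the function $\eta$ is $C^1$-close to one of these profiles.

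Near a point of $A\setminus D$, therefore, the set $\{\eta=\beta^2/3,\ \partial_1\eta>0\}$ is a single graph over the $x_2$-axis, of slope at most $C|\partial_2\psi|$. Each component of this set outside $D$ is bounded, since $\eta\to0$ at infinity, so it ends on $\partial D$. The total length of the components within distance $2$ of $D$ is bounded. Hence only boundedly many of them have length at least $1$, and we call these the \emph{curves}. The set $A$ lies within a bounded distance of $D$ and the curves. Also $\eta\ge\beta^2/4$ on a neighborhood of fixed width of the curves, so their total length is at most $C\Lambda$.

Let $0\le\zeta\le1$ be Lipschitz and vanish on $A$. Multiplying \eqref{eq:eta} by $\zeta^2\eta$ and using c), we get
\begin{equation}\label{eq:small}
\beta^2\int\zeta^2\eta^2\le\int|\nabla\zeta|^2\eta^2+o(\Lambda).
\end{equation}
The choice $\zeta=\min\{1,\dist(\cdot,A)\}$ shows that some curve has length at least $\Lambda/C$. We translate so that it passes through the origin.

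\medskip\noindent{\bf Step 3:} Conclusion.

Shrink the plane by the factor $\Lambda$. By a), the slope of the curves is at most $C\e$ outside a set of bounded length, for every $\e$. So $D$ and the curves converge locally to a finite union $\Sigma$ of points and vertical segments, with at least one segment. The probability measures $\Lambda\eta^2(\Lambda x)\,dx$ converge vaguely to a measure $\mu$. By \eqref{eq:small}, $\mu$ is supported in $\Sigma$. By Step 2, $\mu\ge\nu\mathcal H^1$ on $\Sigma$. Estimate b) is scale invariant, so
\begin{equation}\label{eq:mu}
\Big|\int\partial_1\partial_2\phi\,d\mu\Big|\le C\|\Delta\phi\|_2 .
\end{equation}
Move the origin to the lower end of a maximal segment, so that $\Sigma$ coincides with $\{0\}\times[0,r]$ in $\{|x|\le r\}$ for some $r>0$. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. Take $\phi=x_1\vartheta\big(N^{-1}\log(r/|x|)\big)$. On $\{0\}\times[0,r]$ the function $\partial_1\partial_2\phi$ is nonpositive and has integral $-1$. So the left side of \eqref{eq:mu} is at least $\nu$. But $\|\Delta\phi\|_2^2\le C/N$, a contradiction for large $N$. This proves the energy bound.

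If now $I^{c_n}(\psi_n)\to0$, then by Lemma \ref{lem:known} suitable translates of $\psi_n$ converge to a function independent of $x_2$ whose modulus is not identically $1$. Its energy is infinite, which contradicts Fatou's lemma. \qed

\section{The variational approach}

From now on $c\in(0,\sqrt2)$ is fixed, $I=I^c$ and $L=6\gamma(c)$.

We first check that $\gamma(c)$ is finite. If $u=e^{i\theta}$ and $\theta$ decreases slowly from $0$ to $-2\pi$, then $B(u)=\frac12\int(\theta')^2-\pi c<0$. So $\psi=1+\varrho(x_2)(u(x_1)-1)$ has negative action if $\varrho$ is an even cutoff equal to $1$ on a long interval. Along the segment from $1$ to $\psi$ the momentum is nonnegative. Hence the same segment bounds $\gamma$ at all larger speeds.

\subsection{The functional setting}

Functions of finite energy do not form a linear space. In the spirit of \cite{Ge} we write them as $e^{i\varphi}(1+w)$, and we keep both $\varphi$ and $w$ as unknowns. Let $X$ be the closed subspace of $H^1(\R^2,\R^2\times\C)=H^1(\R^2,\R^4)$ formed by the pairs $z=(\nabla\varphi,w)$, with norm $\|\cdot\|$. Each $z$ determines $\psi=e^{i\varphi}(1+w)$ up to a constant phase. We define
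\[
\mE(z)=\mE(\psi),\qquad \mP(z)=\frac12\int\lan i\partial_1w,w\ran+\eta\,\partial_1\varphi ,
\]
and we denote by $\mathcal L(z)$ the integrand of $I=\mE-c\mP$. Translations and the group $G$ act linearly on $X$ and preserve $\mE$ and $\mP$. For a subgroup $G'$, we write $X^{G'}$ for the space of fixed points.

A function $\chi\in H^2(\R^2,\R)$ acts by the \emph{gauge transformation}
\[
\chi\cdot z=\big(\nabla\varphi+\nabla\chi,\ e^{-i\chi}(1+w)-1\big).
\]
Two points that determine the same $\psi$ are gauge equivalent. Indeed, the difference $\chi$ of their phases is uniformly continuous and $e^{i\chi}-1\in L^2$, so $\chi\in H^2$ modulo $2\pi$.

The integrand of $\mP$ equals $\frac12(-j_1+\partial_1\varphi+\partial_1\im w)$. Hence $\mP$ is gauge invariant. If $\varphi\in H^1(\R)$ on horizontal lines, we also get
\begin{equation}\label{eq:slices}
\int_\R\mathcal L(z)\,dx_1=B(\psi(\cdot,x_2))+\frac12\int_\R|\partial_2\psi|^2\,dx_1\quad\text{for a.e. }x_2 .
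\end{equation}
A wave has such a representative in $X$: take for $\varphi$ its phase, cut off on a large disc. So the two definitions of its momentum agree. The critical points of $I$ in $X$ are exactly the representatives of waves and of constants of modulus one.

The functionals $\mE$ and $\mP$ are polynomials on $X$. With $u=\re w$ and $v=\varphi+\im w$, their quadratic parts are
\[
\mE_2=\int\frac12|\nabla u|^2+\frac12|\nabla v|^2+u^2,\qquad \mP_2=-\int u\,\partial_1v .
\]
In particular $I_2:=\mE_2-c\mP_2\ge(1-c/\sqrt2)\mE_2$. The remaining terms are integrals of monomials of the form $z^3$, $z^4$ and $z^2\nabla z$. Thus
\[
I'(z)\zeta=I_2'(z)\zeta+\int N(z)\cdot\zeta,
\]
where $N(z)$, the Euler--Lagrange expression of those terms, is a sum of monomials $z^2$, $z^3$ and $z\nabla z$.

We give $X$ the Riemannian metric
\[
\|(\nabla\dot\varphi,\dot w)\|_z^2=\|\nabla\dot\varphi\|_{H^1}^2+\|e^{i\varphi}\dot w\|_{H^1}^2 .
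\]
It is invariant under $G$ and under gauge transformations. It is uniformly equivalent to $\|\cdot\|$ as long as $\nabla\varphi$ is bounded in $H^1$, so it is complete. Gradients are taken in this metric.

Let $\kappa_\lambda$ be the Gaussian with $\hat\kappa_\lambda=e^{-\lambda^2|\omega|^2}$, normalized so that $\int\kappa_\lambda=1$.

\begin{lem}\label{lem:gauge}
Let $\mE(\psi)\le E_0$. There is $\lambda\in[1,C(E_0)]$ such that $\big|1-|\kappa_\lambda*\psi|\big|\le\frac12$, and $\lambda=1$ works if $E_0$ is small. For any such $\lambda$, the representative $z$ of $\psi$ with $\varphi=\arg(\kappa_\lambda*\psi)$ satisfies $\|z\|^2\le C(E_0)\,\mE(\psi)$.
\end{lem}

\begin{proof}
Write $\psi_\lambda=\kappa_\lambda*\psi$. By Plancherel, $\int_0^\infty\|\psi-\psi_\lambda\|_2^2\,\lambda^{-3}d\lambda=C\|\nabla\psi\|_2^2$. So, given $\e>0$, some $\lambda\in[1,C(E_0,\e)]$ satisfies
\[
\|1-|\psi_\lambda|\|_2\le\|\psi-\psi_\lambda\|_2+\|\eta\|_2\le\e\lambda .
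\]
Since $|\nabla\psi_\lambda|\le C\sqrt{E_0}/\lambda$, this gives the pointwise bound when $\e$ is small. For small $E_0$ the same argument applies to $\lambda=1$. Then $\|\nabla\varphi\|_{H^1}+\|\nabla\varphi\|_\infty\le C\|\nabla\psi\|_2$. Finally, $|w|\le2|\psi-\psi_\lambda|+|\eta|$ and $\nabla w=e^{-i\varphi}\nabla\psi-i(1+w)\nabla\varphi$.
\end{proof}

As a consequence, $I\ge\nu\mE$ when $\mE$ is small. Moreover, a point of $X^{G'}$ of small energy is joined to $0$ in $X^{G'}$ by a path of small energy.

\subsection{Palais--Smale sequences}

\begin{lem}\label{lem:split}
Let $a\ge0$, $b>0$ and $\Phi=a\mE-b\mP$. Let $z_n$ have bounded energy, and let $\|\nabla\Phi(z_n)\|_{z_n}\to0$. Then there are $k\ge0$ waves $\psi^1,\dots,\psi^k$ of speed $b/a$, with $k=0$ unless $b<\sqrt2a$, such that
\[
\Phi(z_n)\to a\sum_jI^{b/a}(\psi^j).
\]
If $b<\sqrt2a$ and $z^j$ are any representatives of the $\psi^j$, then $z_n$ is gauge equivalent to $\sum_jz^j(\cdot-\xi_n^j)+o(1)$, where $|\xi_n^i-\xi_n^j|\to\infty$ for $i\ne j$.
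\end{lem}

\begin{proof}
By Lemma \ref{lem:gauge} we may assume that $z_n$ is bounded. Suppose that $z_n(\cdot+\xi_n^1)\rightharpoonup z^1$ with $\mE(z^1)>0$. Then $\Phi'(z^1)=0$. The case $a=0$ is impossible, since it gives $\partial_1\psi^1=0$. So $\psi^1$ is a wave of speed $b/a$.

Subtract $z^1(\cdot-\xi_n^1)$ from $z_n$. The mixed terms in $\mE$, $\mP$ and $\Phi'$ tend to zero, by local compactness of the Sobolev embeddings. So the difference is again a bounded Palais--Smale sequence, and its energy has dropped by $\mE(z^1)+o(1)$. After finitely many steps we have
\[
z_n=\sum_{j\le k}z^j(\cdot-\xi_n^j)+r_n,
\]
where the $\xi_n^j$ diverge from one another, $r_n(\cdot+\xi_n^j)\rightharpoonup0$, and every weak limit of translates of $r_n$ has zero energy.

The functions determined by $r_n$ are then close to constants of modulus one on each disc of fixed radius, in $L^2$ and uniformly in the center. So Lemma \ref{lem:gauge} applies to them with $\lambda=1$. It gives bounded representatives $r_n'$ all of whose translates tend weakly to $0$. By \cite[Lemma I.1]{Li}, $r_n'\to0$ in $L^3\cap L^4$. Only the quadratic terms survive, and $2\Phi(r_n')=\Phi'(r_n')r_n'+o(1)\to0$. This proves the first claim.

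If $b<\sqrt2a$ we also get $\mE(r_n')\to0$, so $r_n'\to0$ in $X$. Write $r_n'=\chi_n\cdot r_n$. Since $r_n(\cdot+\xi_n^j)\rightharpoonup0$, near each $\xi_n^j$ we have $e^{i\chi_n}\to1$ in $W^{1,4}_{loc}$. Hence $\chi_n\cdot z_n=\sum_jz^j(\cdot-\xi_n^j)+o(1)$. Changing the representatives $z^j$ amounts to a further gauge transformation, given by a sum of translates of fixed functions of $H^2$.
\end{proof}

\begin{lem}\label{lem:barrier}
For every large $p$ there is $\nu>0$ such that
\[
\|\nabla I(z)-\mu\nabla\mP(z)\|_z\ge\nu(1+\mu)
\]
whenever $\mu\ge0$, $|I(z)|\le L+1$ and $|\mP(z)-p|\le1$.
\end{lem}

\begin{proof}
Otherwise Lemma \ref{lem:split} applies to a sequence $z_n$ in this set and to $\Phi=(1-\theta)I-\theta\mP$, for some $\theta\in[0,1]$. It gives
\[
0\le\lim\Phi(z_n)\le(1-\theta)(L+1)-\theta(p-1).
\]
So $\theta<1$, and the speed $c'=c+\theta/(1-\theta)$ lies between $c$ and $c+(L+1)/(p-1)$. For large $p$ this is a fixed compact subset of $(0,\sqrt2)$. Moreover $\sum_jI^{c'}(\psi^j)\le L+1$. By Theorem \ref{thm:bound}, the number and the energies of the $\psi^j$ are bounded independently of $p$. Then $\lim\mP(z_n)=\sum_j\mP(\psi^j)$ is bounded independently of $p$, a contradiction.
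\end{proof}

\subsection{The flow and the first wave}

Fix a large $p$. Let $\vartheta$ be a cutoff with $\vartheta=0$ on $(-\infty,p-1]$ and $\vartheta=1$ on $[p,\infty)$, and set
\[
\mathcal V=-\nabla I+\vartheta(\mP)\,\mu\nabla\mP,\qquad \mu=\frac{(\nabla I,\nabla\mP)_z^+}{\|\nabla\mP\|_z^2}.
\]
Then $\mP'\mathcal V\ge0$ where $\mP\ge p$, and $I'\mathcal V\le-\|\nabla I-\mu\nabla\mP\|_z^2$ where $\vartheta>0$. Divide $\mathcal V$ by $1+\|\mathcal V\|_z$. Multiply it by a cutoff function of $(I,\mP)$ that equals $1$ on $\{0\le I\le L,\ \mP\le p\}$ and is supported in $\{|I|<L+1,\ \mP<p+1\}$. The resulting field is locally Lipschitz. Its flow, which we call \emph{the flow}, has these properties:
\begin{itemize}
\item it is global, has speed at most $1$, and commutes with $G$;
\item it does not increase $I$, and it preserves $\{\mP>p\}$;
\item on $\{0\le I\le L,\ \mP\le p\}$, where the energy is bounded, the rate of decrease of $I$ can tend to zero only along Palais--Smale sequences.
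\end{itemize}
The last property follows from Lemma \ref{lem:barrier}.

Put $M(b)=\{I<b\}\cup\{\mP>p\}$. For $G'=\{1\}$ or $\{1,\sigma_2\}$, let $b(G')$ be the infimum of the numbers $b$ such that $0$ can be joined to $M(0)$ inside $M(b)\cap X^{G'}$. Since $I\ge\nu\mE$ for small energy, $0<b(G')\le\gamma(c)$. The flow gives a Palais--Smale sequence of bounded energy at the level $b(G')$. By Lemma \ref{lem:split} we conclude:

\begin{prop}\label{prop:first}
The level $b(G')$ is a finite sum of actions of waves. In particular, there is a wave $\psi_1$ with $0<I(\psi_1)\le\gamma(c)$.
\end{prop}

\section{Sums of distant waves}

To prove Theorem \ref{thm:main} we argue by contradiction. From now on we assume:
\begin{equation}\tag{U}
\text{no wave with $I<L$ is geometrically distinct from $\psi_1$.}
\end{equation}
Let $S=I(\psi_1)$, so that $6S\le L$, and write $M_k=M(kS)$. By Proposition \ref{prop:first}, $b(G')$ is a positive multiple of $S$. Center the waves by the condition $\int x\,\eta^2=0$. The centered waves with $I<L$ form a single $G$-orbit $\mQ$, and no two of them are translates of each other. Below we consider sums of $k\le L/S$ translates of elements of $\mQ$.

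\subsection{Fixing the gauge}

For $\lambda$ to be chosen, consider the bounded linear map $\Theta:X\to H^2$ and its kernel:
\[
\Theta(z)=\kappa_\lambda*(\varphi+\im w)-\varphi,\qquad Y=\ker\Theta .
\]
The space $Y$ is invariant under translations and under $G$.

\begin{lem}\label{lem:slice}
There is an absolute constant $\e_0>0$ such that the following holds for large $\lambda$.
\begin{enumerate}
\item Each gauge orbit contains at most one point of $Y$ with $\|w\|_2\le\e_0\lambda$.
\item Each element of $\mQ$ has a representative in $Y$ with $\|w\|_2\le\e_0\lambda S/(2L)$.
\item Let $Z$ be a sum of at most $L/S$ translates of these representatives, and let $\|z-Z\|$ be small. Then $\chi\cdot z\in Y$ for some $\chi$ that depends continuously on $z$, with $\|\chi\|_{H^2}\le C\|z-Z\|$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\chi\cdot z\in Y$ if and only if
\begin{equation}\label{eq:fix}
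\chi=\Theta(z)+\kappa_\lambda*\big[\chi-\sin\chi+\im\big((e^{-i\chi}-1)w\big)\big].
\end{equation}
Use the norm $\|\chi\|_*=\|\chi\|_\infty+\lambda^{-1}\|\chi\|_2$. Since $\|\kappa_\lambda\|_2=C/\lambda$, the last term has Lipschitz constant at most $C(r^2+\|w\|_2/\lambda)$ on the ball $\|\chi\|_*\le r$. So \eqref{eq:fix} is solved by contraction when $\|\Theta(z)\|_*$ and $\|w\|_2/\lambda$ are small. The solution satisfies $\|\chi\|_*\le2\|\Theta(z)\|_*$, and it lies in $H^2$ by \eqref{eq:fix}.

For (2), start from a representative with $\|\varphi\|_\infty\le\e$, obtained by cutting off the phase on a large disc. As $\lambda\to\infty$ we have $\|w\|_2/\lambda\to0$ and $\limsup\|\Theta(z)\|_*\le2\e$. The new representative has $\|w\|_2\le C\e\lambda$. For (3), use that $\Theta(Z)=0$.

For (1), we may assume $\lambda=1$ by scaling. Let $z$ and $z'=\chi\cdot z$ be two such points. Then $\|e^{i\chi}-1\|_2\le2\e_0$ and $\chi-\kappa_1*\chi=\kappa_1*\im(w'-w)$. The second relation gives $|D^2\chi|\le C\e_0$, by Fourier transform. So on each unit disc $\chi$ is within $C\e_0$ of an affine function, and the first relation gives $|e^{i\chi}-1|\le C\e_0$. Since $\chi$ is continuous and vanishes at infinity, $\|\chi\|_*\le C\e_0$. In this ball the only solution of \eqref{eq:fix} is $\chi=0$.
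\end{proof}

We fix $\lambda$ and regard $\mQ$ as a subset of $Y$. The wave determined by $Q\in\mQ$ is denoted by $\psi_Q$.

A point of $Y$ is given by $(u,v)$ through $z=(\kappa_\lambda*\nabla v,\ u,\ v-\kappa_\lambda*v)$. Hence $I_2$ is coercive on $Y$. In the variables $(\hat u,\hat v)$, the form $2I_2$ has the matrix
\[
\mathsf A=\begin{pmatrix}|\omega|^2+2&ic\omega_1\\-ic\omega_1&|\omega|^2\end{pmatrix},\qquad \det\mathsf A=|\omega|^4+2(\beta^2\omega_1^2+\omega_2^2).
\]
Write $\hat z=\mathsf D(\hat u,\hat v)$. Given $\ff\in H^{-1}(\R^2,\R^4)$, the solution $z\in Y$ of $I_2'(z)\zeta=\int\ff\cdot\zeta$, $\zeta\in Y$, is $z=T*\ff$, where $\hat T=\mathsf D\mathsf A^{-1}\mathsf D^*$.

The matrix $\hat T$ is Hermitian, smooth for $\omega\ne0$, and a symbol of order $-2$ at infinity. Near the origin $\hat T=\hat T_0+\hat T_1$, where $|\partial^\alpha\hat T_1|\le C_\alpha|\omega|^{1-|\alpha|}$ and
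\[
\bm\cdot\hat T_0\bm'=\frac12m_3m_3'+\frac{(\omega\cdot\ba(\bm))(\omega\cdot\ba(\bm'))}{\beta^2\omega_1^2+\omega_2^2},\qquad \ba(\bm)=\Big(m_1-\frac c2m_3,\,m_2\Big),
\]
for $\bm,\bm'\in\R^4$. A dyadic decomposition gives $|T|+|\nabla T|\le C/|x|$ for $|x|\le1$, and
\begin{equation}\label{eq:kernel}
|T-T_0|\le C|x|^{-3},\qquad|\nabla(T-T_0)|\le C|x|^{-4}\qquad\text{for }|x|\ge1 .
\end{equation}
Here
\begin{equation}\label{eq:T0}
\bm\cdot T_0(x)\bm'=\frac1{2\pi\beta}(\ba(\bm)\cdot\nabla)(\ba(\bm')\cdot\nabla)\log|x_1+i\beta x_2|\qquad(x\ne0).
\end{equation}
In particular $T,\nabla T\in L^{3/2}$ and $\nabla T\in L^1$. Also $T(-x)=T(x)^t$, and convolution with $T$ maps $H^s$ to $H^{s+2}$. Since $Q=-T*N(Q)$, every $Q\in\mQ$ belongs to all the spaces $H^m$.

\subsection{Finite dimensional reduction}

Given labels $Q_1,\dots,Q_k\in\mQ$ and positions $\xi=(\xi_1,\dots,\xi_k)\in(\R^2)^k$, let
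\[
Z_\xi=\sum_jQ_j(\cdot-\xi_j),\qquad d=d(\xi)=\min_{i\ne j}|\xi_i-\xi_j|,\qquad r(x)=\min_j|x-\xi_j| .
\]
If $k=1$ we set $d=\infty$.

The forms $I''(Q)-I_2''$ are compact on $Y$. So we can choose a finite dimensional $G$-invariant space $V\subset C_0^\infty(\R^2,\R^4)$ such that these forms are as small as we wish on $\ker\Pi$, where $\Pi:Y\to V$ is the $L^2$-orthogonal projection. We may assume that $\Pi$ is onto. Then
\begin{equation}\label{eq:coerc}
I''(z)[\zeta,\zeta]\ge\nu\|\zeta\|^2\quad\text{if }\zeta\in Y\text{ and }\Pi(\zeta(\cdot+\xi_j))=0\text{ for all }j,
\end{equation}
provided that $\|z-Z_\xi\|$ and $1/d$ are small.

The derivatives $\partial_1Q$, $\partial_2Q$ lie in the kernel of $I''(Q)$, so their projections are linearly independent. Let $V_Q$ be the orthogonal complement of these projections in $V$. By the implicit function theorem, every $z\in Y$ close to a sum with large $d$ has \emph{parameters} $(\xi,t)$, defined by
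\[
t_j=\Pi\big(z(\cdot+\xi_j)-Q_j\big)\in V_{Q_j},\qquad\|z-Z_\xi\|\text{ small}.
\]
The parameters and labels are unique up to a permutation.

The points near $Z_\xi$ with given parameters form a convex set, on which $I$ is uniformly convex by \eqref{eq:coerc}. So $I$ has a unique minimizer $z(\xi,t)$ there. It is smooth in $(\xi,t)$ and equivariant under $G$. We set
\[
f(\xi,t)=I(z(\xi,t)).
\]
For $k=1$ this function does not depend on $\xi$, and we call it $f_Q(t)$.

In what follows, $o(\cdot)$ refers to the limit $|t|+1/d\to0$. We have $\|I'(Z_\xi)\|=o(1)$ and $\|z(\xi,t)-Z_\xi\|=o(1)$. For fixed $t$, uniform convexity also gives $f(\xi,t)\to\sum_jf_{Q_j}(t_j)$ as $d\to\infty$. Define
\[
W(\xi)=-\sum_{i<j}\bm_i\cdot T_0(\xi_i-\xi_j)\,\bm_j,\qquad\bm_j=-\int N(Q_j).
\]

\begin{prop}\label{prop:red}
For $|t|+1/d$ small, the function $z=z(\xi,t)$ satisfies
\begin{equation}\label{eq:decay}
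|z|+|\nabla z|\le C(1+r(x))^{-2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:exp}
\nabla_\xi f=\nabla W+o(d^{-3}),\qquad f=\sum_jf_{Q_j}(t_j)+W+o(d^{-2}).
\end{equation}
\end{prop}

\begin{proof}
By the Lagrange multiplier rule, $z=T*\ff$, where
\[
\ff=\fs-N(z),\qquad\fs=\sum_j\fs_j(\cdot-\xi_j),\qquad\fs_j\in V,\quad\fs_j=o(1).
\]
So $\ff$ is bounded in $L^1$, and a bootstrap shows that $z$ is bounded in every $H^m$.

For the decay we use the convolution method of \cite{BL,G3}. Let $K(\rho)$ be the supremum of $|z|+|\nabla z|$ on $\{r\ge\rho\}$. For large $\rho$ we have $|\ff|\le CK(\rho)|z|$ on this set. Splitting the convolution at $\{r=\rho\}$, we get
\[
K(2\rho)\le C\rho^{-2}\|\ff\|_1+CK(\rho)\big(\|T\|_{3/2}+\|\nabla T\|_{3/2}\big)\|z\|_{L^3(\{r\ge\rho\})} .
\]
The last term is at most $K(\rho)/8$ if $\rho$ is large and $|t|+1/d$ is small. Iteration gives \eqref{eq:decay}, and so $|\ff|\le C(1+r)^{-4}$.

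Let $k\ge2$, and let $D_j$ be the disc of center $\xi_j$ and radius $d/2$. Differentiating the constraints, we find
\[
\nabla_{\xi_j}f=-\int_{D_j}\fs\cdot\nabla z=-\int_{D_j}\ff\cdot\nabla z-\int_{D_j}N(z)\cdot\nabla z .
\]
By translation invariance, $N(z)\cdot\partial_az$ is the divergence of a polynomial in $(z,\nabla z)$ with terms of degree at least three. So the last integral is $O(d^{-5})$. Since $\nabla T(-x)=-\nabla T(x)^t$, the contribution of $D_j\times D_j$ to the other integral vanishes, and
\[
\nabla_{\xi_j}f=-\int_{D_j}\int_{\R^2\setminus D_j}\ff(x)\cdot\nabla T(x-x')\,\ff(x')\,dx'\,dx+O(d^{-5}).
\]
If $|x-x'|\le d/4$, then $r(x),r(x')\ge d/4$, and these pairs contribute $O(d^{-6})$. For the other pairs $|\nabla T|\le Cd^{-3}$. Among them, those with $r(x)>\rho$ or $r(x')>\rho$ contribute $O(\rho^{-2}d^{-3})$.

There remain the pairs with $|x-\xi_j|\le\rho$ and $|x'-\xi_i|\le\rho$ for some $i\ne j$. For these, \eqref{eq:kernel} gives $\nabla T(x-x')=\nabla T_0(\xi_j-\xi_i)+O(\rho d^{-4})$. Also $\ff(\cdot+\xi_i)\to-N(Q_i)$ in $L^1_{loc}$ for every $i$. Letting $\rho\to\infty$ slowly, we obtain the first formula in \eqref{eq:exp}.

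For the second one, move each $\xi_j$ with the constant velocity
\begin{equation}\label{eq:spread}
\sum_{i\ne j}\frac{\xi_j-\xi_i}{|\xi_j-\xi_i|}.
\end{equation}
The velocities are bounded. By convexity of the norm, each mutual distance grows at rate at least $2$. It suffices to integrate the first formula along this motion.
\end{proof}

\subsection{The deformation}

Let $k\ge1$ with $(k+1)S\le L$. Let $\mA_\delta$ be the set of labeled parameters with $|t|<\delta$ and $d>1/\delta$, modulo permutations. Let $\mO_\delta\subset X$ be the union of the gauge orbits of those $z\in Y$ that have parameters $(\xi,t)\in\mA_\delta$ and satisfy $\|z-z(\xi,t)\|<\delta$. A superscript minus will denote the part where $f<kS$ or $I<kS$.

By Lemma \ref{lem:slice}, $\mO_\delta$ is open and is the product of $H^2$ with a subset of $Y$. Contract the first factor, and then move $z$ linearly to $z(\xi,t)$. By convexity, this is a $G$-equivariant deformation retraction of $(\mO_\delta,\mO_\delta^-)$ onto $(\mA_\delta,\mA_\delta^-)$. We take $p$ so large that $\mP<p$ on $\mO_\delta$. The next lemma is a version at infinity of a standard argument \cite{GM}.

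\begin{lem}\label{lem:def}
For every small $\delta$, the flow takes each compact subset of $M_{k+1}$ into $M_k\cup\mO_\delta$ in finite time. Moreover, the following holds in each space $X^{G'}$.
\begin{enumerate}
\item The map $H_*(\mA_\delta,\mA_\delta^-)\to H_*(M_{k+1},M_k)$ is onto.
\item There is $\delta'<\delta$ such that every class of $(\mA_{\delta'},\mA_{\delta'}^-)$ that vanishes in $(M_{k+1},M_k)$ also vanishes in $(\mA_\delta,\mA_\delta^-)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\e>0$. By (U) and Lemmas \ref{lem:split} and \ref{lem:slice}, a Palais--Smale sequence in $\{kS\le I\le(k+1)S-\e,\ \mP\le p\}$ eventually enters every $\mO_\delta$. So in this set, and outside any given $\mO_\delta$, the flow decreases $I$ at a rate bounded below.

By Lemma \ref{lem:slice} and the gauge invariance of the metric, there is $\delta_1<\delta$ such that $\mO_{\delta_1}$ is at positive distance from the complement of $\mO_\delta$. An orbit that goes from one to the other outside $M_k$ loses a fixed amount of action. Since $\sup_{\mO_{\delta'}}I\to kS$ as $\delta'\to0$, for small $\delta'$ the orbits that start in $\mO_{\delta'}$ stay in $M_k\cup\mO_\delta$. The orbits that start in a compact subset of $M_{k+1}$ reach $M_k\cup\mO_{\delta'}$ in bounded time. This proves the first claim.

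Applying the flow to a relative cycle, or to a chain that it bounds, gives (1) and (2). Here we use that $H_*(M_k\cup\mO_\delta,M_k)=H_*(\mO_\delta,\mO_\delta^-)$, by excision.
\end{proof}

\section{The critical points at infinity}

\subsection{Properties of the wave}

For an even function $\psi$ and $y\ge0$, we set $\psi^{[y]}(x)=\psi(x_1,|x_2|+y)$. Suppose that $\psi$ comes from a point $z$ that satisfies \eqref{eq:decay}. Then $y\mapsto\psi^{[y]}-\psi$ is continuous with values in $H^1$. So it defines a path in $X$, along which $\varphi$ is fixed. By \eqref{eq:slices},
\begin{equation}\label{eq:slide}
I(\psi^{[y]})=I(z)-\int_{\{|x_2|<y\}}\mathcal L(z).
\end{equation}
As $y\to\infty$ the energy of $\psi^{[y]}$ tends to zero. So the path can be continued to $0$ with small energy, keeping the symmetries of $z$.

\begin{lem}\label{lem:even}
The elements of $\mQ$ are even.
\end{lem}

\begin{proof}
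Otherwise none of them is even, because $G$ is abelian. Let $kS=b(\{1,\sigma_2\})$, and note that $(k+1)S\le L$. We claim that, for small $\delta$, every even point of $\mO_\delta^-$ is joined to $0$ by even points with $I<kS$.

We may assume that the point is $z=z(\xi,t)$. No $\xi_j$ lies on the $x_1$-axis. So the least distance $y_0$ from the $\xi_j$ to this axis is at least $d/2$. By \eqref{eq:slide}, it suffices to show that $\int_{\{|x_2|<y\}}\mathcal L(z)\ge0$ for all $y$.

By \eqref{eq:decay} there is $\rho$, independent of $\delta$, such that $|w|$ is small on the lines of height $|x_2|\le y_0-\rho$. On these lines $\psi=|\psi|e^{i\theta}$, with $|\psi|^2\ge c^2/2$ and $\theta\to0$ at both ends. Hence
\[
B(\psi(\cdot,x_2))\ge\int_\R\frac12|\psi|^2(\partial_1\theta)^2+\frac14\eta^2-\frac c2\eta\,\partial_1\theta\ge0 .
\]
This settles the case $y\le y_0-\rho$. For larger $y$, by \eqref{eq:ham} and \eqref{eq:slices},
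\[
\int_{\{|x_2|<y\}}\mathcal L(z)=\sum_j\int_{\{|x_2|<y\}}|\partial_2\psi_{Q_j}(x-\xi_j)|^2+o(1)\ge\min_{Q\in\mQ}\int_{\{x_2<-\rho\}}|\partial_2\psi_Q|^2+o(1).
\]
The minimum is positive by analyticity, and the claim follows.

By Lemma \ref{lem:def}, there is an even path from $0$ to $M(0)$ in $M_k\cup\mO_\delta$. If it leaves $M_k$, then just after the last time it is outside $M_k$ it lies in $\mO_\delta^-$. By the claim, $0$ is joined to $M(0)$ by an even path in $M_k$. By compactness this path lies in $M(b)$ for some $b<kS$, a contradiction.
\end{proof}

Thus $\mQ=\{Q,\sigma_1Q\}$, where the two elements may coincide. Let $G_Q$ be the stabilizer of $Q$.

\begin{lem}\label{lem:dipole}
There is $\alpha\ne0$ such that, for any labels,
\[
W(\xi)=\frac{\alpha^2}{2\pi\beta}\sum_{i<j}\re\,(\tilde\xi_i-\tilde\xi_j)^{-2},\qquad\text{where }\tilde x=x_1+i\beta x_2 .
\]
\end{lem}

\begin{proof}
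Let $\bm=-\int N(Q)$. Since $Q$ is even, $\ba(\bm)=(\alpha,0)$, and $\sigma_1Q$ gives the same vector. The formula then follows from \eqref{eq:T0}.

Suppose that $\alpha=0$. From $Q=-T*N(Q)$, \eqref{eq:kernel} and $N(Q)=O(|x|^{-4})$ we get $|Q|+|\nabla Q|=o(|x|^{-2})$. So $q=o(|x|^{-2})$ for the wave $\psi_Q$. On the other hand, by \eqref{eq:four}, $R^2q(Rx)$ converges in distributions, as $R\to\infty$, to a nonzero multiple of
\[
\Big(\int\big(1+\tfrac{c^2}4\big)\eta^2+c^2|\partial_2\psi_Q|^2\Big)\,\partial_1\partial_2\log|\tilde x| .
\]
(The term $\Delta\eta$ disappears in the limit, because $\eta\in L^2$.) This does not vanish away from the origin, a contradiction.
\end{proof}

The second assertion of the next lemma is in the spirit of Hofer's description of mountain pass points \cite{Ho}.

\begin{lem}\label{lem:path}
There is a $G_Q$-invariant $\zeta\in Y$, with $I''(Q)[\zeta,\zeta]<0$ and $e:=\Pi\zeta\in V_Q\setminus\{0\}$, such that:
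\begin{enumerate}
\item there is a path $U:[-1,1]\to X^{G_Q}$ with $U(-1)=0$, $I(U(1))<0$, $U(s)=Q+s\zeta$ for small $s$, and $I(U(s))\le S-\nu s^2$;
\item for small $\tau\in V_Q$ orthogonal to $e$, the function $s\mapsto f_Q(se+\tau)$ is uniformly concave near $0$, and its maximum $\bar f_Q(\tau)$ is at least $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\partial_2\psi_Q$ solves the linearized equation and vanishes on $\{x_2=0\}$. By unique continuation, $\phi=\partial_2^2\psi_Q(\cdot,0)$ is not identically zero. So $\operatorname{sgn}(x_2)\,\partial_2\psi_Q$ is a $G_Q$-invariant variation on which $I''$ vanishes, and it is not a solution of the linearized equation. Hence $I''(Q)$ has a negative direction in $X^{G_Q}$.

Gauge directions and translations lie in the kernel of $I''(Q)$, and $Y$ is a complement of the gauge directions by \eqref{eq:fix}. Adding such directions, we get an invariant negative direction $\zeta\in Y$ with $\Pi\zeta\in V_Q$. By \eqref{eq:coerc}, $e\ne0$. The second derivative of $f_Q$ at $0$ in the direction $e$ is the minimum of $I''(Q)$ on $\Pi^{-1}(e)$, so it is negative. This gives the concavity.

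Next we build a path through $Q$. One half is $\psi_Q^{[y]}$, $y\ge0$, continued to $0$. By \eqref{eq:ham} and \eqref{eq:slide}, its action is $S-\int_{\{|x_2|<y\}}|\partial_2\psi_Q|^2<S$ for $y>0$. The other half is
\[
\psi_Q\big(x_1,(|x_2|-y)^+\big)-\e\,\big(1-|x_2|/y\big)^+\phi(x_1),\qquad\e=\e_1\min\{y^2,1\},\quad y>0 .
\]
The slice $\psi_Q(\cdot,0)$ has $B=0$ by \eqref{eq:ham}, and $B'=\phi$ by \eqref{eq:TW}. So, for small $\e_1$, the action of this function is at most
\[
S-\e y\|\phi\|_2^2+C\e^2(y+y^{-1})\le S-\tfrac12\e y\|\phi\|_2^2 ,
\]
which is negative for large $y$. Both halves lie in $X^{G_Q}$. With $Q$ removed, they lie in different components of $M_1$, because $b(\{1\})\ge S$.

Let $s^*(\tau)$ be the maximum point in (2). Consider a small box $|s-s^*|<\delta$, $|\tau|<\delta'$. By concavity, each point of $\{f_Q<S\}$ is joined in this set to one of the two layers $s-s^*=\pm\delta/2$. For $\delta'\ll\delta$ both layers lie in $\{f_Q<S\}$. If $\bar f_Q(\tau)<S$ for some $\tau$, then the layers are joined to each other. By the retraction of Section 5.3, the two halves of our path would then lie in the same component of $M_1$. This proves (2).

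It also shows that the two halves approach $Q$ on opposite sides of $\{s=s^*\}$. So they can be joined, in $\{I<S\}\cap X^{G_Q}$, to the two halves of the segment $Q+s\zeta$. Changing the sign of $\zeta$ if necessary, we get (1).
\end{proof}

If $\sigma_1Q\ne Q$, we attach $\sigma_1\zeta$ and $\sigma_1U$ to $\sigma_1Q$. We write $\zeta_j$, $e_j$, $U_j$ for the objects attached to the label $Q_j$, and we define
\[
\Gamma(\xi,s)=\sum_jU_j(s_j)(\cdot-\xi_j),\qquad s\in[-1,1]^k .
\]

\begin{lem}\label{lem:upper}
As $d\to\infty$, uniformly in $s$, we have $I(\Gamma(\xi,s))=\sum_jI(U_j(s_j))+o(1)$ and
\begin{equation}\label{eq:upper}
I(\Gamma(\xi,s))\le kS+W(\xi)+o(d^{-2})-\nu|s|^2 .
\end{equation}
\end{lem}

\begin{proof}
The first claim is clear, and it gives \eqref{eq:upper} when $|s|$ is bounded below. By \eqref{eq:decay} with $k=1$, both $\|I'(Z_\xi)\|$ and $\Pi(Z_\xi(\cdot+\xi_j)-Q_j)$ are $O(d^{-2})$. By \eqref{eq:coerc}, $\|z(\xi,0)-Z_\xi\|=O(d^{-2})$. So $I(Z_\xi)=f(\xi,0)+O(d^{-4})$. For small $s$, Taylor's formula gives $I(\Gamma)\le I(Z_\xi)+Cd^{-2}|s|-2\nu|s|^2$, and we conclude by \eqref{eq:exp}.
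\end{proof}

\subsection{The change of topology}

We work in $X^{G'}$, in one of the following two cases:
\[
G'=\{1\}\ \text{ and }\ k=1;\qquad\text{or}\qquad G'=G,\ \ \mQ=\{Q\}\ \text{ and }\ 2\le k\le5 .
\]
A \emph{type} $\mC$ is a connected component of the space of $G'$-invariant labeled configurations of $k$ distinct points. We denote by $m$ the number of $G'$-orbits in such a configuration, and we put $\mC^-=\mC\cap\{W<0\}$. We take the $s_j$ equal along each orbit, so that $s\in[-1,1]^m$.

Let $\mathsf c$ be a relative cycle of $(\mC,\mC^-)$, and let $R\mathsf c$ be its dilation by a large factor $R$. By \eqref{eq:upper}, the restriction of $\Gamma$ to $R\mathsf c\times[-1,1]^m$ is a relative cycle of $(M_{k+1},M_k)$. Its class depends only on the class of $\mathsf c$, and we denote it by $\Gamma_*[\mathsf c]$.

\begin{prop}\label{prop:top}
If $k\ge2$, assume that $|\nabla W|\ge\nu d^{-3}$ on every type. Then
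\[
\Gamma_*:\bigoplus_{\mC}H_{n-m}(\mC,\mC^-)\longrightarrow H_n(M_{k+1},M_k)
\]
is an isomorphism for every $n$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:def} we can work in the sets $\mA_\delta$, one type at a time.

\medskip\noindent{\bf Step 1:} The variables $s$.

Write $t_j=s_je_j+\tau_j$, with $\tau_j\perp e_j$. The Hessian of $f$ in $t$ is the minimum of $I''(z(\xi,t))$ under the linearized constraints. Testing it with $\sum_j\dot s_j\zeta_j(\cdot-\xi_j)$, corrected by $o(1)$, shows that $f$ is uniformly concave in $s$. Let $s^*(\xi,\tau)=o(1)$ be the maximum point and $\bar f(\xi,\tau)$ the maximum value. By \eqref{eq:exp},
\begin{equation}\label{eq:barf}
\nabla_\xi\bar f=\nabla W+o(d^{-3}),\qquad\bar f=\sum_j\bar f_{Q_j}(\tau_j)+W+o(d^{-2}),
\end{equation}
where $S\le\bar f_{Q_j}(\tau)\le S+C|\tau|^2$.

Let $\mathcal B_\delta=\{(\xi,\tau):\xi\in\mC,\ d>1/\delta,\ |\tau|<\delta\}$ and $\mathcal B_\delta^-=\mathcal B_\delta\cap\{\bar f<kS\}$. We may replace the sets $\mA_\delta$ by the cofinal family
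\[
\{(\xi,\tau)\in\mathcal B_{\delta'},\ |s-s^*|<\delta\},\qquad\delta'\ll\delta .
\]
There $f<kS$ whenever $|s-s^*|\ge\delta/2$. Pushing $s$ radially away from $s^*$ decreases $f$. It takes any compact subset of $\{\bar f<kS\}\cup\{s\ne s^*\}$ into $\{f<kS\}$. So these two sets have the same homology, and our pair has the homology of
\[
(\mathcal B_{\delta'},\mathcal B_{\delta'}^-)\times(\R^m,\R^m\setminus\{0\}),
\]
compatibly with inclusions.

For small $s$, the point $\Gamma(R\xi,s)$ has parameters $(R\xi,(s_je_j)_j)+O(R^{-2})$. For the other values of $s$ it lies in $M_k$. So $\Gamma_*[\mathsf c]$ is the image of the product of $R\mathsf c\times\{0\}$ with the generator of $H_m(\R^m,\R^m\setminus\{0\})$. If $k=1$, then $\mC^-$ and $\mathcal B_\delta^-$ are empty, and the proof is complete.

\medskip\noindent{\bf Step 2:} The variables $(\xi,\tau)$.

Let $k\ge2$ and fix a small $\delta$. We choose a small $\e>0$ and then $\delta'\ll\e$. Starting from $\mathcal B_{\delta'}$, keep $\tau$ fixed and move $\xi$ by $\dot\xi=-\nabla W/|\nabla W|$, stopping when $W=-\e$.

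While $d$ goes from $2\rho$ to $\rho$, the function $W$ drops by at least $\nu\rho^{-2}$. The total drop is at most $2\e$. So $d\ge\nu\e^{-1/2}$ at all times, and the motion stays in $\mathcal B_\delta$ if $\e$ is small.

By \eqref{eq:barf}, $\bar f$ decreases along the motion. If $\bar f\le kS-\e'$ initially, then \eqref{eq:barf} and $\bar f_{Q_j}\ge S$ give $Cd^{-2}\ge\e'$ at all later times. So $W$ decreases at a rate bounded below. Hence each compact subset of $\mathcal B_{\delta'}^-$ reaches $\{W=-\e\}$ in finite time. At the points reached we have $W\le-\nu d^{-2}$, and $\bar f<kS$ for all $|\tau|<\delta'$. So we can contract $\tau$ to $0$ and then dilate $\xi$, keeping $\bar f<kS$ there.

It follows that every relative cycle of $(\mathcal B_{\delta'},\mathcal B_{\delta'}^-)$ is homologous in $(\mathcal B_\delta,\mathcal B_\delta^-)$ to a cycle $R\mathsf c\times\{0\}$. By Lemma \ref{lem:def}(1), $\Gamma_*$ is onto.

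Finally, let $\Gamma_*[\mathsf c]=0$. By Lemma \ref{lem:def}(2), $R\mathsf c\times\{0\}$ bounds in $(\mathcal B_{\delta'},\mathcal B_{\delta'}^-)$ for large $R$. Apply the motion to the bounding chain, and forget $\tau$. The motion preserves $\mC^-$, and it takes the part in $\mathcal B_{\delta'}^-$ into $\mC^-$. So $[\mathsf c]=0$.
\end{proof}

\begin{lem}\label{lem:sym}
We have $\sigma_1Q=Q$.
\end{lem}

\begin{proof}
Otherwise, by Proposition \ref{prop:top} with $k=1$, the paths $U$ and $\sigma_1U$ give independent classes in $H_1(M_2,M_1)$. Consider the square
\[
(s_1,s_2)\mapsto U(s_1)+(\sigma_1U)(s_2)\big(\cdot-(0,R)\big).
\]
For this configuration $W<0$, by Lemma \ref{lem:dipole}. By Lemma \ref{lem:upper}, for large $R$ the square lies in $M_2$, and its sides $s_1=1$ and $s_2=1$ lie in $M_1$. The other two sides are $U$ and a translate of $\sigma_1U$. So the two classes are equal, a contradiction.
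\end{proof}

\section{Proof of Theorem \ref{thm:main}}

By Lemmas \ref{lem:even} and \ref{lem:sym}, $\mQ=\{Q\}$, and $Q$ and $U$ are $G$-invariant. From now on all sets are intersected with $X^G$. We describe positions in the coordinates $(x_1,\beta x_2)$, and we omit the positive factor in front of $W$.

\subsection{Configurations of at most five points}

Let $2\le k\le5$. Suppose first that all the points lie on one axis. Then $W=\pm\sum_{i<j}|\tilde\xi_i-\tilde\xi_j|^{-2}$, and the motion \eqref{eq:spread} shows that $|\nabla W|\ge\nu d^{-3}$. On the $x_2$-axis $\mC^-=\mC$, and the type contributes nothing. On the $x_1$-axis $\mC^-$ is empty and $\mC$ is contractible. So the type contributes one class, of degree $m=\lceil k/2\rceil$.

The other types are the rectangle $(\pm a,\pm b)$ and the rhombus $(\pm a,0)$, $(0,\pm b)$, each with or without a fifth point at the origin. In all four cases $\mC=\{a,b>0\}$, the distance $d$ is comparable to $\min\{a,b\}$, and
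\[
W=(b^2-a^2)\Big(\frac{A_1}{a^2b^2}-\frac{A_2}{(a^2+b^2)^2}\Big).
\]
The constants are given in the following table, whose last two columns are explained below.
\[
\begin{array}{l|c|c|c|c|c|c}
\text{type}&k&m&A_1&A_2&\text{zeros}&\text{homology}\\ \hline
\text{rectangle}&4&1&1/2&1/2&1&\text{none}\\
\text{rhombus}&4&2&1/4&4&3&\text{degree }3\\
\text{rectangle and origin}&5&2&1/2&9/2&3&\text{degree }3\\
\text{rhombus and origin}&5&3&9/4&4&1&\text{none}
\end{array}
\]
As a function of $a/b$, the potential has one zero if $A_2<4A_1$ and three zeros if $A_2>4A_1$. All of them are simple. Moreover $\partial_aW\sim-2A_1a^{-3}$ as $a/b\to0$, and $\partial_bW\sim2A_1b^{-3}$ as $b/a\to0$. By homogeneity, $|\nabla W|\ge\nu d^{-3}$.

With one zero, $\mC^-$ is a sector and $H_*(\mC,\mC^-)=0$. With three zeros, $\mC^-$ consists of two sectors, and $H_*(\mC,\mC^-)$ is $\Z_2$, in degree $1$. Proposition \ref{prop:top} now gives:
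\begin{enumerate}
\item[a)] $H_*(M_3,M_2)$ is $\Z_2$ in degree $1$, generated by the pair on the $x_1$-axis;
\item[b)] $H_*(M_4,M_3)$ is $\Z_2$ in degree $2$, generated by the triple on the $x_1$-axis;
\item[c)] the rhombus gives a nonzero class in $H_3(M_5,M_4)$;
\item[d)] $H_4(M_6,M_5)=0$.
\end{enumerate}

The generator in b) is a square, with one variable for the origin and one for the pair. The side on which the origin carries $U(-1)=0$ is the generator in a). The other three sides lie in $M_2$, by Lemma \ref{lem:upper}. So the connecting map $H_2(M_4,M_3)\to H_1(M_3,M_2)$ is injective. Since $H_2(M_3,M_2)=0$, we obtain
\begin{equation}\label{eq:H2}
H_2(M_4,M_2)=0 .
\end{equation}

For the rhombus with $b=1$, denote the potential by $W_4(a)$. It vanishes at $a=1$ and $a=2\pm\sqrt3$, and the values $a=\frac12$ and $a=4$ lie in different components of $\{W_4<0\}$. So the class in c) is represented by the chain $\mathsf R$ obtained from $\Gamma$ by placing the points at
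\[
(\pm Ra,0),\quad(0,\pm R),\qquad\text{with }a\in[\tfrac12,4],\quad s\in[-1,1]^2,
\]
for $R$ large. By d) and the exact sequence of the triple $(M_6,M_5,M_4)$,
\begin{equation}\label{eq:alive}
[\mathsf R]\ne0\quad\text{in }H_3(M_6,M_4).
\end{equation}

\subsection{Conclusion}

We contradict \eqref{eq:alive} by adding two points $(0,\pm Ry)$, with $y>1$. The potential of the six points is $R^{-2}W_6$, where
\[
W_6(a,y)=W_4(a)+\frac{4(a^2-y^2)}{(a^2+y^2)^2}-\frac2{(y-1)^2}-\frac2{(y+1)^2}-\frac1{4y^2}.
\]
The second term is at most $4/y^2$. The next two add up to at most $-4/y^2$, by convexity. Hence $W_6(a,y)<W_4(a)$ for all $y>1$. We can also fix $y_0>1$, close to $1$, such that $W_6(a,y_0)<0$ for all $a\in[\frac12,4]$.

For $z\in X^G$ and $y\ge y_0$, consider the path in $X^G$
\[
z\diamond y:\quad s\mapsto z+U(s)\big(\cdot-(0,Ry)\big)+U(s)\big(\cdot+(0,Ry)\big),\qquad s\in[-1,1].
\]
We extend this operation to chains. By Lemma \ref{lem:upper} we can fix $R$ so large that the chains
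\[
\mathsf R\diamond y_0\qquad\text{and}\qquad\partial\mathsf R\diamond[y_0,y_1]
\]
lie in $\{I<6S\}$, for every $y_1>y_0$. For the first one this is due to the choice of $y_0$. For the second one, note that on $\partial\mathsf R$ either $a\in\{\frac12,4\}$, so that $W_6<W_4<0$, or some $|s_j|$ equals $1$. Since $I(U(1))<0$, we may also assume that the ends $s=1$ of both chains lie in $\{I<4S\}$.

The cycle $\partial\mathsf R$ lies in $\{I<4S\}$. Identity \eqref{eq:H2} holds for every large value of the threshold $p$. We use it with a threshold $p'>p+2\max_s|\mP(U(s))|$, and we denote the corresponding sets by $M_k'$. It gives a $3$-chain $\mathsf C$ in $M_4'$ such that $\partial\mathsf R+\partial\mathsf C$ lies in $M_2'$.

As $y\to\infty$, the action and the momentum are asymptotically additive along $z\diamond y$, uniformly for $z$ in a compact set. Recall that $I(U(s))\le S$. So, for $y_1$ large:
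\begin{itemize}
\item $\mathsf C\diamond y_1$ lies in $M_6$, and its end $s=1$ lies in $M_4$;
\item $(\partial\mathsf R+\partial\mathsf C)\diamond y_1$ lies in $M_4$.
\end{itemize}
Therefore
\[
\mathsf R\diamond y_0+\partial\mathsf R\diamond[y_0,y_1]+\mathsf C\diamond y_1
\]
is a $4$-chain in $M_6$. Its boundary is the sum of $(\partial\mathsf R+\partial\mathsf C)\diamond y_1$, the ends $s=1$, and the ends $s=-1$. The first two lie in $M_4$. Since $U(-1)=0$, the ends $s=-1$ are $\mathsf R$, a chain supported in $\partial\mathsf R$, and $\mathsf C$. So the boundary equals $\mathsf R$ modulo chains in $M_4$.

This contradicts \eqref{eq:alive}. Hence (U) is false: there is a wave $\psi_2$, geometrically distinct from $\psi_1$, with $I(\psi_2)<6\gamma(c)$. Its action is positive by Lemma \ref{lem:known}(4), and the bound on $\gamma$ was proved at the beginning of Section 4. \qed

\begin{thebibliography}{99}

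\bibitem{Ba} A. Bahri, \emph{Critical points at infinity in some variational problems}, Pitman Res. Notes Math. Ser. 182, Longman, 1989.

\bibitem{BC} A. Bahri and J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).

\bibitem{BR} J. Bellazzini and D. Ruiz, \emph{Finite energy traveling waves for the Gross--Pitaevskii equation in the subsonic regime}, Amer. J. Math. 145 (2023), 109--149; arXiv:1911.02820.

\bibitem{BGS} F. B\'ethuel, P. Gravejat and J.-C. Saut, \emph{Travelling waves for the Gross--Pitaevskii equation II}, Comm. Math. Phys. 285 (2009).

\bibitem{BS} F. B\'ethuel and J.-C. Saut, \emph{Travelling waves for the Gross--Pitaevskii equation I}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 70 (1999), 147--238.

\bibitem{BL} J. L. Bona and Y. A. Li, \emph{Decay and analyticity of solitary waves}, J. Math. Pures Appl. 76 (1997).

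\bibitem{CM} D. Chiron and M. Mari\c s, \emph{Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity}, Arch. Ration. Mech. Anal. 226 (2017).

\bibitem{CP} D. Chiron and E. Pacherie, \emph{Smooth branch of travelling waves for the Gross--Pitaevskii equation in $\R^2$ for small speed}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021), 1937--2038.

\bibitem{CS} D. Chiron and C. Scheid, \emph{Multiple branches of travelling waves for the Gross--Pitaevskii equation}, Nonlinearity 31 (2018).

\bibitem{Fa} A. Farina, \emph{From Ginzburg--Landau to Gross--Pitaevskii}, Monatsh. Math. 139 (2003).

\bibitem{Ge} P. G\'erard, \emph{The Gross--Pitaevskii equation in the energy space}, Contemp. Math. 473, Amer. Math. Soc., 2008.

\bibitem{GPS} K. A. Gorshkov, D. E. Pelinovsky and Yu. A. Stepanyants, \emph{Normal and anomalous scattering, formation and decay of bound states of two-dimensional solitons described by the Kadomtsev--Petviashvili equation}, JETP 77 (1993).

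\bibitem{G1} P. Gravejat, \emph{A non-existence result for supersonic travelling waves in the Gross--Pitaevskii equation}, Comm. Math. Phys. 243 (2003).

\bibitem{G2} P. Gravejat, \emph{Limit at infinity and nonexistence results for sonic travelling waves in the Gross--Pitaevskii equation}, Differential Integral Equations 17 (2004).

\bibitem{G3} P. Gravejat, \emph{Decay for travelling waves in the Gross--Pitaevskii equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).

\bibitem{GM} D. Gromoll and W. Meyer, \emph{On differentiable functions with isolated critical points}, Topology 8 (1969).

\bibitem{Gui} C. Gui, \emph{Hamiltonian identities for elliptic partial differential equations}, J. Funct. Anal. 254 (2008).

\bibitem{GLQW} C. Gui, S. Lai, G. Qin and J. Wei, \emph{Planar Gross--Pitaevskii traveling waves at every subsonic speed}, arXiv:2609.08906.

\bibitem{Ho} H. Hofer, \emph{A note on the topological degree at a critical point of mountainpass-type}, Proc. Amer. Math. Soc. 90 (1984).

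\bibitem{JPR} C. A. Jones, S. J. Putterman and P. H. Roberts, \emph{Motions in a Bose condensate V}, J. Phys. A 19 (1986).

\bibitem{JR} C. A. Jones and P. H. Roberts, \emph{Motions in a Bose condensate IV}, J. Phys. A 15 (1982).

\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

\bibitem{LWWY} Y. Liu, Z. Wang, J. Wei and W. Yang, \emph{From KP-I lump solution to travelling waves of Gross--Pitaevskii equation}, arXiv:2110.15472.

\bibitem{LW} Y. Liu and J. Wei, \emph{Multi-vortex traveling waves for the Gross--Pitaevskii equation and the Adler--Moser polynomials}, SIAM J. Math. Anal. 52 (2020).

\bibitem{LWY} Y. Liu, J. Wei and W. Yang, \emph{Lump type solutions: B\"acklund transformation and spectral properties}, arXiv:2312.01063.

\bibitem{Ma} M. Mari\c s, \emph{Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity}, Ann. of Math. 178 (2013).

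\bibitem{St} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988).

\end{thebibliography}

\end{document}
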